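# Two-Way Pushdown Automata Revisited: A Converse to Cook's Theorem

Claude

*Autonomous unpublished manuscript*

## Abstract

A two-way deterministic pushdown automaton (2-DPDA) has one read-only head and one stack. A classical theorem of Cook states that every 2-DPDA language is decidable in linear time on a unit-cost random access machine (RAM).

We first prove a converse. Every language decidable in linear time on a multitape Turing machine, or on a logarithmic-cost RAM, is recognized by a 2-DPDA, with no padding of the input. More generally, $k$ heads suffice for time $O(n^k)$. This determines the power of $k$-head 2-DPDAs up to one logarithmic factor. It also shows that any proof that a language is not 2-DPDA recognizable is a superlinear time lower bound.

We then show that a pushdown is stronger than a counter already over a *unary* alphabet, and hence over bounded languages. This question goes back to the early 1990's, and the separation was known to follow from $\mathsf{L}\neq\mathsf{P}$. We prove it unconditionally, and in a stronger form: for every $k$, unary $k$-head 2-DPDAs are strictly more expressive than unary two-way deterministic finite automata with $k+1$ heads. Finally, we show that the context-free language of concatenations of nontrivial palindromes is 2-DPDA recognizable.

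## 1 Introduction

A *two-way deterministic pushdown automaton (2-DPDA)* is a finite automaton with a stack, whose head moves in both directions over a read-only input [14]. Restricting the stack to a counter gives *two-way deterministic one-counter automata (2-DOCA)*. Further removing the zero test gives the deterministic *two-way one-counter nets* studied by Almagor, Cadilhac and Yeshurun [1].

For the two weaker models, combinatorial arguments show that simple languages are not recognizable [1, 9]. As observed in [1], no such argument is known for pushdowns, and it is open whether 2-DPDAs recognize all context-free languages [10]. The main known limitation is Cook's theorem [6]: although a 2-DPDA may run for exponentially many steps, its language is decidable in linear time on a RAM.

One might expect 2-DPDAs to capture only a small part of linear time. They cannot write on the tape, and they have no evident way of returning to a position after leaving it. The next example suggests why this expectation is wrong.

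▶ **Example 1.** Consider a machine with two stacks that halts within $n$ steps. We let head position $t$ of a 2-DPDA stand for *time* $t$ in this computation. Suppose that step $t$ pops the first stack, and we want the popped symbol. We walk left, using the pushdown to count pushes and pops of that stack, until we meet the matching push. There we read the symbol. We then walk right until we meet the matching pop, which brings us back to $t$, although we never stored $t$. The operations at the positions we pass are not written anywhere, but they concern earlier times, so they can be recomputed recursively.

Our second topic is the gap between a pushdown and a counter. The argument of [9] separating them needs inputs that carry much information, and it says nothing about unary or bounded languages.

▶ **Example 2.** On input $a^n$, the head of a 2-DOCA acts as a second counter. By moving a number $x$ between the head and the counter, the automaton can multiply or divide $x$ by constants, test its residues, and compare it with $n$. It can therefore iterate Collatz-like maps on $\{0,\ldots,Kn\}$, for any constant $K$. To diagonalize against all 2-DOCAs, one 2-DPDA must follow such orbits for *every* $K$, with a number of states that does not depend on $K$.

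**Related Work.** Cook [5] showed that multihead two-way pushdown automata recognize exactly $\mathsf{P}$. Galil [10] related 2-DPDAs to complexity classes by means of reductions and padding, and Monien [21] showed that the unary encoding of every language in $\mathsf{P}$ is 2-DPDA recognizable. Recently, Heath [15] simulated RAMs by cyclic circuits with polylogarithmic overhead, and Balasubramanian and Majumdar [3] encoded $T$ steps of a Turing machine by a *nondeterministic* pushdown system of size $T^{1/2+o(1)}$. Our simulation is deterministic and has constant overhead. This is essential for one head, since any larger overhead leaves too little time even to read the input.

Ibarra, Jiang, Tran and Wang [18] proved that, over bounded languages, reversal-bounded pushdowns and counters are equivalent. Candidates for separating the unrestricted models were studied in [18, 23]. De Biasi and Yakaryılmaz [8] state the unary question as open, and note that $\mathsf{L}\neq\mathsf{P}$ would answer it.

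We borrow several ideas. Our intermediate machine is essentially Baker's linear Lisp [2]. Following a value back and forth with a stack is the mechanism of Girard's geometry of interaction, in the form of [13]. Simulating a logarithmic-cost RAM with tree storage goes back to Paul and Reischuk [22]. Lemma 12 is a finite analogue of Rokhlin's lemma from ergodic theory.

**Contribution and Paper Organization.** In Section 3 we prove the converse to Cook's theorem (Theorem 4). In Section 4 we separate pushdowns from counters, and from an additional head, over a unary alphabet (Theorem 9). In Section 5 we obtain a 2-DPDA for concatenations of palindromes (Theorem 15). Section 6 lists open problems. We do not settle whether all context-free languages are 2-DPDA recognizable, but Corollary 8 shows what a negative answer would entail.

## 2 Preliminaries

**Two-Way Automata.** A *2-DPDA($k$)* has a deterministic finite control, a pushdown, and $k$ read-only heads on $\vdash w\dashv$. Positions are numbered $0,\ldots,n+1$, where $n=|w|$, and all heads start at $0$. A transition depends on the state, the scanned letters and the top of the pushdown. It replaces the top symbol by a word and moves each head by at most one position. A word is accepted if the run reaches the accepting state. The automaton is *halting* if all its runs are finite.

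A 2-DPDA is a 2-DPDA($1$). A 2-DOCA is a 2-DPDA whose pushdown is a counter with zero tests, and we assume w.l.o.g. that its updates are in $\{-1,0,1\}$. A *2-DFA($k$)* has $k$ heads and no pushdown.

We describe pushdown automata by recursive procedures whose parameters, local variables and results range over finite sets. The activation records are kept on the pushdown, so a call that returns leaves the pushdown as it found it. Head positions are global, and are *not* restored on return.

**Random Access Machines.** All machines are deterministic. A RAM has addition, subtraction, tests and indirect addressing [7]. Under *unit cost* each instruction costs $1$. Under *logarithmic cost* it costs the total bit length of the addresses and values involved.

A *word RAM* has words of $\Theta(\log n)$ bits and unit cost, and also has Boolean operations, shifts, multiplication and division. Its input, over a fixed alphabet, is *packed*, with $\Theta(\log n)$ letters per word.

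▶ **Theorem 3** (Cook [6]). *The language of a 2-DPDA($k$) is decidable on a RAM in $O(n^k)$ instructions on numbers of $O(\log n)$ bits.*

## 3 Linear Time is 2-DPDA Recognizable

▶ **Theorem 4.** *Let $k\ge1$, and let $g$ be a function on words that is computable*

1. *in time $O(n^k)$ on a multitape Turing machine, or*
2. *in time $O(n^k)$ on a logarithmic-cost RAM, or*
3. *in time $O(n^k/\log n)$ on a word RAM.*

*For every 2-DPDA $\mathcal B$, the language $g^{-1}(L(\mathcal B))$ is recognized by a 2-DPDA($k$), which is halting if $\mathcal B$ is. In particular, every language decidable within one of these bounds is recognized by a halting 2-DPDA($k$).*

We first pass to a machine that moves data but never copies it. We then simulate this machine along the lines of Example 1.

### 3.1 Pairing Machines

A *term* over a finite set $\Gamma$ of labels is either $\bot$ or $\gamma(u,v)$, where $\gamma\in\Gamma$ and $u,v$ are terms. A *pairing machine* has a finite control and finitely many registers $r_1,r_2,\ldots$, which hold terms and are initially $\bot$. Each non-halting state carries one of the following instructions.

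- $\mathtt{swap}(i,j)$ exchanges $r_i$ and $r_j$. We allow $i=j$.
- $\mathtt{pack}(\gamma)$ sets $(r_1,r_2)\leftarrow(\gamma(r_1,r_2),\bot)$.
- $\mathtt{unpack}$ requires $r_1$ to have the form $\gamma(u,v)$, and sets $(r_1,r_2)\leftarrow(u,v)$.

We only consider machines that never unpack $\bot$.

*Step $t$* leads from time $t$ to time $t+1$ and executes the instruction of the current state $q_t$. The next state is $q_{t+1}=\delta(q_t,\sigma_t,\gamma_t)$. Here $\sigma_0\sigma_1\cdots$ is the sequence $\vdash w\dashv\dashv\cdots$, and $\gamma_t$ is the label removed in step $t$, or a dummy value if the step is not an $\mathtt{unpack}$.

Each state emits at most one letter. If the machine halts at time $T\ge1$, its output consists of the letters emitted by $q_1,\ldots,q_{T-1}$.

▶ **Lemma 5.** *Every function $g$ as in Theorem 4 is computed by a pairing machine in $O(n^k)$ steps.*

**Proof.** A register can hold a list of labels or of terms, with a bottom marker, that supports push and pop in $O(1)$ steps. The machine packs the input letters into a list as they arrive, and then reverses it. Two lists simulate a Turing tape, which proves case 1.

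For case 2, we represent numbers by lists of bits. They can be copied bit by bit, compared, added and subtracted in linear time. We represent the memory by a binary trie indexed by addresses. A trie node with content $c$ and subtries $u_0,u_1$ is the term $\mathsf{node}(c,\mathsf{fork}(u_0,u_1))$. An untouched subtrie is a special leaf, which is expanded when first entered.

To access an address, we descend along its bits. At each node we unpack twice, and push the direction and the two parts not entered onto an auxiliary list (a zipper [17]). After reading or replacing the content, we pop this list and repack the trie. This takes $O(1)$ steps per address bit. Hence every instruction is simulated in time proportional to its logarithmic cost.

For case 3, computing $n$ in binary and storing the packed input take $O(n)$ steps. As above, every instruction other than multiplication and division takes $O(\log n)$ steps. For these two, we split words into $O(1)$ digits of $\lfloor\frac14\log_2 n\rfloor$ bits. We tabulate all products of two digits, and all quotients of a two-digit number by a digit, in $n^{3/4}(\log n)^{O(1)}$ steps. Long multiplication and normalized long division then use $O(1)$ lookups, shifts, additions and subtractions. ◀

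### 3.2 Simulating a Pairing Machine

Fix a pairing machine and an input on which it halts at time $T<c(n+2)^k$, where $c$ is a constant of the machine.

#### Construction – Intuitive Overview

The heads of the automaton store a time, and nothing else. Every node of a term is created by one $\mathtt{pack}$ step, its *birth*. Since no instruction copies a term, the node is removed by at most one $\mathtt{unpack}$ step, its *death*. To learn the label removed at some step, we follow the node back to its birth, read the label there, and follow the node forward to its death. This returns us to the step we came from.

A node may spend part of its life below another node. We skip such a period by recursively following the parent, while the pushdown remembers which child we were following.

#### The Clock

List the tuples $(h_1,\ldots,h_k,j)\in\{0,\ldots,n+1\}^k\times\{0,\ldots,c-1\}$ in reflected Gray-code order, with $h_1$ changing fastest. The automaton represents time $t$ by the $t$-th tuple, counting from $0$. It keeps each $h_i$ as a head position, and keeps $j$ and the parities of the $h_i$ in its state.

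Consecutive tuples differ by $1$ in a single coordinate. The change is determined by $j$, the parities and the end-markers. The automaton can therefore increment this *clock*, decrement it, and test it for zero. It can also read $\sigma_t$. This is the letter under the first head if all other coordinates are $0$, and is $\dashv$ otherwise.

#### The Procedures

We use three procedures with the following specifications. In each, $t$ is the clock value at the call.

- $\mathrm{State}$ returns $q_t$ and ends with the clock at $t$.
- $\mathrm{Back}(i)$ assumes that $r_i\neq\bot$ at time $t$. It ends with the clock at the birth of the root of $r_i$.
- $\mathrm{Forth}(i)$ assumes that $r_i\ne\bot$ at time $t$ and that its root eventually dies. It ends with the clock at the death of that root.

Given an instruction and a register $i$, let $i'$ be the register exchanged with $i$ if the instruction is a swap involving $i$. Otherwise let $i'=i$.

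**State.** If the clock is $0$, return the initial state. Otherwise:

1. Decrement the clock and let $q\leftarrow\mathrm{State}$.
2. If the instruction of $q$ is not $\mathtt{unpack}$, let $\gamma$ be the dummy value. If it is $\mathtt{unpack}$, call $\mathrm{Back}(1)$, call $\mathrm{State}$ to obtain an instruction $\mathtt{pack}(\gamma)$, increment the clock, and call $\mathrm{Forth}(1)$.
3. Read the current letter $\sigma$, increment the clock, and return $\delta(q,\sigma,\gamma)$.

**Back($i$).** Decrement the clock and call $\mathrm{State}$ to obtain the current instruction.

1. If it is a $\mathtt{pack}$ and $i=1$, return.
2. If it is $\mathtt{unpack}$ and $i\in\{1,2\}$, call $\mathrm{Back}(1)$ and then $\mathrm{Back}(i)$.
3. Otherwise, call $\mathrm{Back}(i')$.

**Forth($i$).** Call $\mathrm{State}$ to obtain the current instruction.

1. If it is $\mathtt{unpack}$ and $i=1$, return.
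2. If it is a $\mathtt{pack}$ and $i\in\{1,2\}$, increment the clock, call $\mathrm{Forth}(1)$, increment the clock again, and call $\mathrm{Forth}(i)$.
3. Otherwise, increment the clock and call $\mathrm{Forth}(i')$.

▶ **Lemma 6.** *For every $t\le T$, a call to $\mathrm{State}$ at time $t$ terminates and meets its specification.*

**Proof.** The claim holds at time $0$. Assume that it holds at all times up to some $\tau<T$.

*First, $\mathrm{Back}$ is correct when called at any time $t\le\tau$.* We use induction on $t$. Let $\nu$ be the root of $r_i$ at time $t$. Then $t>0$, and the procedure correctly obtains the instruction of step $t-1$.

In case 1, this step is the birth of $\nu$. In case 2, at time $t-1$ the node $\nu$ is the $i$-th child of the root $\nu'$ of $r_1$. By induction, $\mathrm{Back}(1)$ moves the clock to the birth $s<t-1$ of $\nu'$. At time $s$, the node $\nu$ is the root of $r_i$, so induction also applies to the second call. In case 3, the combination of $\mathtt{pack}$ and $i=2$ is impossible, since $\mathtt{pack}$ leaves $r_2=\bot$. Hence $\nu$ is the root of $r_{i'}$ at time $t-1$, and induction applies.

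*Second, $\mathrm{Forth}$ is correct when called at time $t$ on a root $\nu$ that dies at a step $d\le\tau$.* We use induction on $d-t$. Since $t\le d\le\tau$, the procedure correctly obtains the instruction of step $t$.

In case 1 we have $t=d$. In case 2, the node $\nu$ becomes the $i$-th child of a new node $\nu'$. It must become a root again before it dies, so $\nu'$ dies at some step $u$ with $t<u<d$. By induction, $\mathrm{Forth}(1)$ moves the clock from $t+1$ to $u$. At time $u+1$, the node $\nu$ is the root of $r_i$, so induction also applies to the second call. In case 3, the combination of $\mathtt{unpack}$ and $i=2$ is impossible, since $\nu$ would be overwritten and would never die. Hence $\nu$ is the root of $r_{i'}$ at time $t+1$, and induction applies.

*Finally, consider $\mathrm{State}$ at time $\tau+1$.* Its first call returns $q_\tau$. If step $\tau$ unpacks a node $\nu$, then $\mathrm{Back}(1)$ reaches the birth $s<\tau$ of $\nu$, where the label of $\nu$ is read correctly. At time $s+1$, the node $\nu$ is the root of $r_1$, and it dies at step $\tau$. So $\mathrm{Forth}(1)$ restores the clock to $\tau$. In all cases the procedure returns $\delta(q_\tau,\sigma_\tau,\gamma_\tau)=q_{\tau+1}$ with the clock at $\tau+1$. ◀

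**Proof of Theorem 4.** Take a pairing machine for $g$ from Lemma 5. We simulate $\mathcal B$ on $\vdash g(w)\dashv$, representing the position of each letter by the time at which it is emitted. Times $0$ and $T$ represent the end-markers.

To move the head of $\mathcal B$, we move the clock in the same direction until it is $0$, or until $\mathrm{State}$ returns a state that emits a letter or halts. The clock never exceeds $T$. By Lemma 6 all these calls terminate. They run above the pushdown contents of $\mathcal B$ and leave them intact.

For the last assertion, let $g$ be the characteristic function of the language. ◀

### 3.3 Consequences

Write $\mathsf{RAM}_{\log}(T)$ and $\mathsf{RAM}_{\mathrm{unit}}(T)$ for the languages decidable in time $O(T)$ under the two cost measures. Theorems 3 and 4 give the following.

▶ **Corollary 7.** *For every $k\ge1$,*
$$\mathsf{RAM}_{\log}(n^k)\ \subseteq\ \text{2-DPDA}(k)\ \subseteq\ \mathsf{RAM}_{\mathrm{unit}}(n^k)\cap\mathsf{RAM}_{\log}(n^k\log n).$$

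The case $k=1$ helps explain the absence of combinatorial techniques noted in [1].

▶ **Corollary 8.** *A language that is not 2-DPDA recognizable has no linear-time algorithm on multitape Turing machines or on logarithmic-cost RAMs. In particular, a context-free language that is not 2-DPDA recognizable would give a superlinear lower bound for context-free recognition in both models.*

## 4 2-DPDA vs 2-DOCA: A Unary Separation

▶ **Theorem 9.** *There is a unary language that is 2-DPDA recognizable but not 2-DOCA recognizable. Moreover, for every $k\geq1$, the unary 2-DFA($k+1$) languages form a proper subclass of the unary 2-DPDA($k$) languages.*

We prove Theorem 9 in three steps. In Section 4.1 we view the automaton as a piecewise affine map on $O(n^k)$ points. In Section 4.2 we replace this map by its first-return map on only $\varepsilon n^k$ points. The new map may have many more pieces, and much larger coefficients. In Section 4.3 we show that a fixed 2-DPDA can nevertheless iterate it, using at most two tape cells per point, up to lower-order terms. This leaves room to diagonalize.

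### 4.1 Presburger Systems

Consider a family of sets $Z_n\subseteq[-Kn,Kn]^k\cap\mathbb Z^k$, for $n\ge1$ and a constant $K$. It is *definable* if $\{(n,x)\mid x\in Z_n\}$ is definable in Presburger arithmetic. Definable families of functions and of points are defined likewise. We often omit the index $n$. Let $e=(1,0,\ldots,0)$.

We use three standard consequences of quantifier elimination and semilinearity [12].

- **(P1)** The domain of a definable function has a finite partition into definable pieces, on each of which the function has the form $Ax+bn+c$ with rational $A,b,c$.
- **(P2)** For every definable $Z$ there is $M\ge1$ with the following property. For each fixed multiple $M'$ of $M$, all but $O(n^{k-1})$ points $x\in Z_n$ have both $x+M'e$ and $x-M'e$ in $Z_n$.
- **(P3)** A fixed definable function can be evaluated in time $(\log n)^{O(1)}$. A fixed definable set can be listed within that time per element.

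For (P2), let $M$ be a common multiple of the moduli in a quantifier-free formula for $Z$. Translation by $\pm M'e$ then changes membership only within bounded distance of finitely many hyperplanes. For (P3), use binary search with quantifier-free formulas, and note that the lexicographic successor in a definable set is definable.

A *Presburger system* of dimension $k$ consists of a definable set $C_n\subseteq\mathbb Z^k$, a definable total function $F_n\colon C_n\to C_n$, and definable points $s_n,t_n\in C_n$. It *accepts* $a^n$ if the $F_n$-orbit of $s_n$ contains $t_n$. We disregard the empty word.

▶ **Lemma 10.** *Every unary 2-DFA($k+1$) language is accepted by a Presburger system of dimension $k$. Every unary 2-DOCA language is accepted by one of dimension $1$.*

**Proof.** A configuration consists of a state and $k+1$ integers, where $k=1$ for a 2-DOCA. We may assume that the automaton accepts only when all these integers are $0$.

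In an accepting run of a 2-DOCA with states $Q$, the counter never exceeds $|Q|(n+2)$. Otherwise, take the run up to the first time it does, and consider the last visit to each positive counter value. Two of these visits have the same state and head position, so the steps between them repeat forever. We therefore treat runs that exceed this bound as stopped.

Call a configuration *critical* if a head is on an end-marker or the counter is $0$. In a noncritical configuration, the transition depends only on the state. Until the next critical configuration, the states thus follow an ultimately periodic sequence, and the displacement after $\tau$ steps is a Presburger function of $\tau$. It follows that the map $F$ sending a critical configuration to the next critical one is definable. If there is no next one, we let $F$ fix the configuration.

The initial and accepting configurations are critical. A critical configuration is determined by $k$ integers and a tag from a finite set. The tag gives the state, the first integer that makes the configuration critical, and whether that integer is $0$ or $n+1$. We store the tag in the residue of the first coordinate, after multiplying this coordinate by the number of tags. ◀

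▶ **Remark 11.** The proof also covers heads that sense coincidences. It suffices to call a configuration critical when two heads meet as well.

### 4.2 Thinning a System

▶ **Lemma 12.** *Let $\mathcal S$ be a Presburger system of dimension $k$, and let $\varepsilon>0$. There are finitely many Presburger systems of dimension $k$, all accepting the same language as $\mathcal S$, such that for every large $n$ one of them has at most $\varepsilon n^k$ points.*

**Proof.** Let $\mathcal S=(C,F,s,t)$. We use a probability $\rho>0$, an integer $\ell$ and a prime $q$, to be chosen in this order. The *color* of a point $x$ is
$$\big(x\bmod q,\ \lfloor qx/n\rfloor\big),$$
computed coordinatewise. The colors range over a finite set independent of $n$, and each color class is definable.

The *window* of $x$ is the sequence $x,F(x),\ldots,F^{\ell-1}(x)$. Let $D$ be the set of points whose window has no repeated point. A point of $D$ *clashes* if its window has a repeated color.

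We claim that there is a constant $B$, independent of $q$, such that for every large prime $q$, at most $Bn^k/q$ points clash once $n$ is large. Fix $0\le i<j<\ell$. By (P1), there are finitely many pieces on each of which
$$d\cdot\big(F^i(x)-F^j(x)\big)=Ax+bn+c,$$
with integral $A,b,c$ and an integer $d>0$. Take $q$ larger than $2d$ and than the absolute values of all entries of $A$ and $c$, for all these pieces. Consider the points $x\in D$ in one piece.

- If $A\ne0$, equal colors imply $Ax+bn+c\equiv0\pmod q$. This is a nontrivial linear congruence, with at most $(2Kn+1)^{k-1}\lceil(2Kn+1)/q\rceil$ solutions in the box.
- If $A=0$ and $b\ne0$, then for large $n$ the two points differ by at least $n/(2d)>n/q$ in some coordinate. Their colors differ in the second component.
- If $A=0$ and $b=0$, the difference $c/d$ is a nonzero integer vector whose entries have absolute value less than $q$. The colors differ in the first component.

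Summing over the pairs $i,j$ and the pieces proves the claim.

For a set $R$ of colors, let $X^R$ consist of the points $s$ and $t$, all points with a color in $R$, and all points of $D$ whose window contains no color from $R$. This set is definable. If each color is put in $R$ independently with probability $\rho$, then
$$\mathbb E\,|X^R_n|\ \le\ 2+\big(\rho+(1-\rho)^\ell\big)\,|C_n|+Bn^k/q.$$
Since $|C_n|=O(n^k)$, we can choose $\rho$, then $\ell$, and then $q$, so that the right-hand side is at most $\varepsilon n^k$ for all large $n$. For each such $n$, some $R$ satisfies $|X^R_n|\le\varepsilon n^k$.

It remains to turn every $X=X^R$ into a system. For $x\in X$, let $G(x)=F^j(x)$ for the least $j\in\{1,\ldots,\ell\}$ with $F^j(x)\in X$. If there is no such $j$, let $G(x)=x$. The function $G$ is definable.

In the second case, $F(x)\notin X$ and the window of $F(x)$ contains no color from $R$. Hence $F(x)\notin D$. Its window then has a repeated point, so it contains the entire orbit of $F(x)$, which therefore avoids $X$. Consequently, the $G$-orbit of $s$ is the intersection of $X$ with the $F$-orbit of $s$. Since $t\in X$, the system $(X,G,s,t)$ accepts the same language as $\mathcal S$. ◀

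### 4.3 Jump Tables

A *jump table* of size $m$ consists of two functions $f_1,f_2$ from $\{0,\ldots,m-1\}$ to itself, a source position, and a target position. It is *positive* if the $f_2$-orbit of the source contains the target.

Put $f_0(p)=p+1$. A position $p>0$ is *regular* if
$$f_i(p)=f_{i-1}\big(f_i(p-1)\big)\qquad\text{for } i=1,2.$$

An *encoding* of the table is a word made of $m$ consecutive *cells*. Cell $p$ is either a *record* $\bullet\,\mathrm{bin}(f_1(p))\,\#\,\mathrm{bin}(f_2(p))$ or the single letter $\circ$. The letter $\circ$ is allowed only when $p$ is regular. The source and target cells are records that carry additional marks.

The *short form* of an encoding replaces each maximal block of $\circ$'s by its length, written in binary between delimiters. A fixed Turing machine expands a short form in at most $c_0$ steps per letter of the encoding, where $c_0$ is an absolute constant.

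▶ **Lemma 13.** *There is a 2-DPDA that halts on every encoding of a jump table and decides whether the table is positive.*

**Proof.** The automaton can move from cell $x$ to cell $2x+b$, for $b\in\{0,1\}$. It walks to cell $0$ while pushing two tokens per cell, advances one cell per popped token, and then advances $b$ more cells. By repeating this from cell $0$, it can reach a cell whose number is on the pushdown in binary, with the most significant bit on top.

We define procedures $\mathrm{Jump}_i$ that move the head from cell $p$ to cell $f_i(p)$. The procedure $\mathrm{Jump}_0$ moves to the next cell. Let $i\in\{1,2\}$. If cell $p$ is a record, $\mathrm{Jump}_i$ pushes $\mathrm{bin}(f_i(p))$ and goes to that cell. Otherwise, it moves to cell $p-1$, calls $\mathrm{Jump}_i$, and then calls $\mathrm{Jump}_{i-1}$. Termination and correctness follow by induction on $i$, and then on $p$.

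The main procedure pushes $m$ tokens and goes to the source. For each token, it tests whether the current cell is the target and then calls $\mathrm{Jump}_2$. This inspects the whole orbit of the source. ◀

In the next lemma, the size of the table does not depend on the number of affine pieces or on their coefficients. Only the number of records does.

▶ **Lemma 14.** *For every Presburger system $(C,F,s,t)$ of dimension $k$, there is a multitape Turing machine that, given $n$ in binary, runs in time $n^{k-1}(\log n)^{O(1)}$ and outputs the short form of an encoding of a jump table. The table has size at most $2|C_n|$, the encoding has $O(n^{k-1})$ records, and the table is positive iff the system accepts $a^n$.*

**Proof.** By (P1), partition $C$ into pieces $C^1,\ldots,C^r$ such that $F(x)=A_jx+b_jn+c_j$ on $C^j$. Choose $M$ that satisfies (P2) for every $C^j$ and makes every vector $w_j=MA_je$ integral. Let $Y^j=F(C^j)$. Choose a multiple $M'$ of $M$ that satisfies (P2) for every $Y^j$.

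**Positions.** Let
$$V=C\ \uplus\ \{(j,y)\mid 1\le j\le r,\ y\in Y^j\}.$$
Then $|V|\le2|C|$. Define the *successor* of $x\in C$ to be $x+Me$, and that of $(j,y)$ to be $(j,y+M'e)$, whenever these belong to $V$. This partitions $V$ into maximal chains of successors. We list the chains one after another, ordered lexicographically by their first elements, and identify each element of $V$ with its position in the list.

**Functions.** Define
$$f_1(x)=x+M'e,\qquad f_1(j,y)=(j,y+w_j)$$
whenever the right-hand side belongs to $V$. Otherwise, let $f_1$ fix its argument. Define
$$f_2(x)=(j,F(x))\ \text{ for } x\in C^j,\qquad f_2(j,y)=y.$$
The function $f_2$ alternates between the two parts of $V$, and $f_2\circ f_2=F$ on $C$. With source $s$ and target $t$, the table is therefore positive iff $a^n$ is accepted.

**Records.** Call a point *good* in the following cases.

- A point $x\in C^j$ is good if $x-Me$, $\ x+M'e$ and $x-Me+M'e$ all belong to $C^j$.
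- A point $(j,y)$ is good if $y-M'e$, $\ y+w_j$ and $y-M'e+w_j$ all belong to $Y^j$.

If both $x$ and $x+Me$ belong to $C^j$, then $F(x)+w_j\in Y^j$. By (P2), only $O(n^{k-1})$ points $y\in Y^j$ thus have $y+w_j\notin Y^j$. Together with (P2) for the other translations, this shows that all but $O(n^{k-1})$ points of $V$ are good.

We check that every good point $v$ is regular. It is the successor of a point $u$. The function $f_1$ acts by the same translation on $u$ and $v$, so $f_1(v)$ is the successor of $f_1(u)$. This is the condition for $i=1$.

For $i=2$, suppose first that $v=x\in C^j$. Then $u=x-Me\in C^j$, and
$$f_1(f_2(u))=f_1\big(j,F(x)-w_j\big)=(j,F(x))=f_2(v).$$
If instead $v=(j,y)$, then $u=(j,y-M'e)$, and
$$f_1(f_2(u))=f_1(y-M'e)=y=f_2(v).$$
It therefore suffices to use records for $s$, $t$, and the points that are not good.

**Computation.** The set of points that need records is definable, and so is the set of first elements of chains. The functions $f_1,f_2$ on points are definable, as are the maps sending a point to the first and last elements of its chain.

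By (P3), we can list the $O(n^{k-1})$ chains with their lengths. Prefix sums give the position of the first element of each chain. We then list the triples $(v,f_1(v),f_2(v))$ for the points $v$ that need records. The position of a point is the position of the first element of its chain plus its offset. Hence a constant number of sorting passes converts all points to positions and puts the records in order. The gaps between records give the lengths of the blocks of $\circ$'s. The total time is $n^{k-1}(\log n)^{O(1)}$. ◀

### 4.4 Proof of Theorem 9

By Lemma 10, it suffices to prove two statements about Presburger systems of dimension $k$.

**Every such system accepts a 2-DPDA($k$) language.** On input $a^n$, a Turing machine can convert $n$ to binary, run the machine of Lemma 14, and expand its output, all in time $O(n^k)$. Apply Theorem 4 to this function and the automaton of Lemma 13.

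**Some unary 2-DPDA($k$) language is accepted by no such system.** Fix an enumeration $\mathcal M_0,\mathcal M_1,\ldots$ of multitape Turing machines. Fix a universal machine that simulates $T$ steps of $\mathcal M_i$ in $O(T\log T)$ steps, with a constant depending on $i$ [16].

We define $g(a^n)$ as follows. Compute $n$ in binary, and write $n=2^i n'$ with $n'$ odd. Simulate $\mathcal M_i$ on $n$, and then run the expansion machine on its output. Allow $n^k$ steps for the simulation and the expansion together. If they finish, output the result, and otherwise output the empty word. The function $g$ is computable in time $O(n^k)$.

Let $\mathcal B$ be the automaton of Lemma 13, arranged to accept the encodings of tables that are *not* positive. By Theorem 4, the unary language $L=g^{-1}(L(\mathcal B))$ is recognized by a 2-DPDA($k$).

Let $\mathcal S$ be any Presburger system of dimension $k$. Apply Lemma 12 with $\varepsilon=1/(4c_0)$. Let $\mathcal M_i$ be a machine that applies Lemma 14 to each of the finitely many resulting systems, and outputs the short form whose table has the least size.

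Consider $n=2^in'$, where $n'$ is large and odd. The simulation of $\mathcal M_i$ takes $n^{k-1}(\log n)^{O(1)}=o(n^k)$ steps. The encoding has length at most $2\varepsilon n^k+O(n^{k-1}\log n)$, so its expansion takes at most $n^k/2+o(n^k)$ steps. Both finish in time.

Thus $g(a^n)$ encodes a table that is positive iff $\mathcal S$ accepts $a^n$. It follows that $a^n\in L$ iff $\mathcal S$ does not accept $a^n$. ◀

## 5 Concatenations of Palindromes are 2-DPDA Recognizable

Fix an alphabet, and let $P$ be the set of palindromes of length at least $2$. The language $P^*$, known as *palstar*, is a traditional test case for fast context-free recognition [20]. Galil and Seiferas [11] gave a linear-time algorithm for it on the unit-cost RAM, and a 2-DPDA for $P^2$. Their time bound is too weak for Theorem 4, so we improve it by a logarithmic factor.

▶ **Theorem 15.** *The language $P^*$ is decidable in time $O(n/\log n)$ on a word RAM. Hence it is recognized by a halting 2-DPDA.*

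We use the following result of Kempa and Kociumaka [19]. After deterministic preprocessing of a packed word over a fixed alphabet in time $O(n/\log n)$, the length of the longest common prefix of any two suffixes can be found in constant time. We apply it to $w\#w^R$. We can then find, in constant time, the maximal palindrome with a given center, or the maximal extension of a periodic factor. The first step below is the argument of [11], and the second follows an idea used in [4].

**Proof.** Write $w[i,j)$ for the factor of $w$ between positions $i$ and $j$, and call $i+j$ its *center*. Let $\ell=\lfloor\eta\log n\rfloor$. We take $\eta>0$ small enough that all tables below, which are indexed by $O(\ell)$ letters and bits, can be built in time $O(\sqrt n)$. We assume that $n$ is large. A palindrome is *long* if its length is at least $4\ell$.

**Basic palindromes.** Call $u\in P$ *prime* if no proper prefix of $u$ is in $P$. Let $v\in P$, and let $u$ be its prime prefix, which is also a suffix of $v$. Call $v$ *basic* if $|v|\in\{|u|,\,2|u|-1,\,2|u|+1\}$.

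A border of a palindrome is a palindrome. If $|u|<|v|\le2|u|-2$, the two occurrences of $u$ would overlap in a proper border of length at least $2$, contradicting primality. If $|v|=2|u|$ or $|v|\ge2|u|+2$, then $v=uv'u$, where $v'$ is empty or in $P$. By induction, every word of $P^*$ is a product of basic palindromes.

A long prime palindrome has no period smaller than $2\ell$, since such a period would give a proper border of length at least $2$.

**Candidate centers.** We compute a set $Z$ with at most one element in each range $[2x,2x+2\ell)$, where $x$ is a multiple of $\ell$. The set will contain the center of every long palindromic factor that has no period smaller than $2\ell$.

One table lookup finds all centers of long palindromes in a range. If there is exactly one, we put it in $Z$. Suppose there are at least two, say $c<c'$, and let $p=c'-c<2\ell$. Every long palindrome centered in the range contains the interval $H=[x-\ell,x+2\ell)$. Composing the reflections at $c$ and $c'$ shows that $H$ has period $p$. Let $[\alpha,\beta)$ be the maximal extension of $H$ with this period. We put $\alpha+\beta$ in $Z$ if it lies in the range.

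To see that this suffices, let $w[i,j)$ be a long palindrome centered in the range that does not have period $p$. The interval $J=[\alpha,\beta)\cap[i,j)$ and its mirror image are maximal $p$-periodic subintervals of $[i,j)$. They overlap in at least $2\ell>p$ letters, because $H$ and its mirror image do. Hence they are equal. So $J$ is a symmetric proper subinterval of $[i,j)$, which forces $J=[\alpha,\beta)$ and $i+j=\alpha+\beta$.

**Bundles.** For $c\in Z$, let $I_c$ be the set of all $i$ such that $w[i,c-i)$ is a long palindrome. This is an interval, computable in constant time. If it is nonempty, its right endpoint is $\lfloor c/2\rfloor-2\ell$.

A *bundle* is a pair $(c,I)$, where $I$ is a subinterval of $I_c$ with at most $\ell$ elements. It represents the palindromes $w[i,c-i)$ for $i\in I$. We construct $O(n/\ell)$ bundles that represent all basic factors longer than $8\ell$.

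Let $c(i)$ be the least $c\in Z$ with $i\in I_c$, if there is one. If the prime palindrome starting at $i$ is long, then its center is $c(i)$. To compute this function, scan $Z$ in increasing order, and keep a stack of the unassigned intervals up to the current right endpoint. Each center adds at most one interval, removes some intervals entirely, and cuts at most one. In time $O(|Z|)$, we obtain $O(|Z|)$ intervals on which $c(i)$ is constant. Cutting them into parts of at most $\ell$ elements gives $O(n/\ell)$ bundles, which represent all long prime factors.

A nonprime basic factor that starts at $i$ and is longer than $8\ell$ has a long prime prefix. It therefore has no period smaller than $2\ell$, so its center belongs to $Z$. This center equals $2(c(i)-i)\pm1$. As $i$ ranges over one of the bundles above, these values meet $O(1)$ elements of $Z$, and each such element $c'$ determines at most two values of $i$. For each of them, we add the bundle $(c',\{i\})$ if $i\in I_{c'}$.

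**Dynamic programming.** Let $R[j]=1$ iff $w[0,j)\in P^*$, so that $R[0]=1$. We compute $R$ from left to right in blocks of $\ell$ bits. Split each bundle into at most two, so that its endpoints $c-i$ lie in a single block, and assign it to that block.

To process a block, we first apply $R[c-i]\leftarrow R[c-i]\vee R[i]$ for every bundle $(c,I)$ assigned to it and all $i\in I$. The bits $R[i]$ are already final, since the palindromes are long. Using a table for reversing bit strings, each bundle takes constant time.

We then close the block under appending palindromes of lengths $2,\ldots,8\ell$. This depends on $O(\ell)$ letters of $w$ and bits of $R$, and takes one lookup.

Every update appends a word of $P$, and every basic factor is accounted for. Hence $R$ is correct, and the total time is $O(n/\ell)$. The last assertion follows from Theorem 4. ◀

## 6 Research Directions

**The logarithmic gap.** Corollary 7 places 2-DPDAs between linear time under the two RAM cost measures. We do not know whether either inclusion is strict. A natural intermediate question is whether Theorem 4 extends to machines that copy a pointer in constant time. Our proof relies on each node being unpacked at most once.

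**Separations.** The language of Theorem 9 is obtained by diagonalization, and it would be interesting to find a natural witness. We also leave open whether some unary 2-DPDA language is recognized by no *nondeterministic* two-way one-counter automaton. Lemma 12 uses determinism in an essential way.

**Closure.** By Theorems 3 and 4, every 2-DPDA($k$) is equivalent to a halting 2-DPDA($k+1$), so one additional head suffices for complementation. We do not know whether this head can be avoided.
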